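\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\Lo}{\mathcal L}
\newcommand{\Lh}{\widehat{\mathcal L}}
\newcommand{\Or}{\mathcal O}
\newcommand{\dd}{\mathfrak D}
\newcommand{\der}{\mathfrak d}
\newcommand{\uu}{\mathfrak u}
\newcommand{\uh}{\widehat{\mathfrak u}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\kk}{\mathfrak k}
\newcommand{\tg}{\mathfrak t}
\newcommand{\bb}{\mathfrak b}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gm}{\mathfrak g^{\mathfrak m}}
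\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\dmr}{\mathfrak{dmr}}
\newcommand{\pdmr}{\mathfrak{pdmr}}
\newcommand{\pls}{\mathfrak{pls}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Res}{\mathrm{Res}}

\begin{document}
\title{Anatomical decompositions of zeta elements and associators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown wrote down explicit solutions $\psi_{-1},\psi_3,\psi_5,\ldots$ of the double shuffle equations with poles, and conjectured that the motivic Lie algebra of mixed Tate motives over the integers can be expanded in Lie brackets of them. We prove this conjecture in all weights and depths. Conversely, every such expansion without poles satisfies the pentagon equation, and is therefore motivic by the recently proved Deligne--Drinfeld conjecture. We give a similar description of all associators and find all relations between the $\psi$'s. We also disprove the conjecture on the linearised equations from which these expansions were expected to follow. The starting point is a closed formula for the $\psi$'s as derivations of the fundamental Lie algebra of the Tate curve.
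\end{abstract}
\maketitle

\section{Introduction}

\subsection{The motivic Lie algebra}
The motivic Lie algebra $\gm$ of mixed Tate motives over $\mathbb Z$ is free on zeta elements $\sigma_3,\sigma_5,\ldots$. By \cite{BrMTZ} we may regard it as a space of Lie polynomials in two letters $e_0,e_1$, equipped with the Ihara bracket $\{\,,\}$. One has
$$\gm\subset\grt\subset\dmr\ ,$$
where $\grt$ is the Grothendieck--Teichm\"uller Lie algebra and $\dmr$ is Racinet's double shuffle Lie algebra \cite{R}. The Deligne--Drinfeld conjecture
\begin{equation}\label{DD}
\gm=\grt
\end{equation}
was proved in the recent preprint \cite{OAI}; further proofs are given in \cite{W,Hi}. Our concern is a different question: how to write down the elements of $\gm$ in explicit coordinates.

\subsection{Polar solutions}
Brown \cite{Anat} proposed to look for such coordinates in the Lie algebra $\pdmr$ of solutions to the double shuffle equations modulo products in a space $\Or$ of sequences of rational functions $f^{(d)}(x_1,\ldots,x_d)$, $d\geq1$. His main theorems exhibit elements $\psi_{-1},\psi_3,\psi_5,\ldots\in\pdmr$ by closed formulae, recalled in \S\ref{sectpsi}. Let $\Lo$ be the Lie algebra they generate. If $f\in\Lo$ has weight $w$, let $f^+$ be its truncation to depths $d<w$. Let $\Lo^+$ be the span of these truncations, and let $\Res:\Lo^+\to\Or$ take the residue of each $f^{(d)}$ along $x_d=0$. Its kernel $\kappa$ consists of the elements of $\Lo^+$ without poles \cite[Lemma 11.5]{Anat}.

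Brown conjectured that every zeta element lies in $\Lo^+$, and called the resulting expansion its \emph{anatomy}.

\begin{thm}\label{thmanatomy}
We have $\gm\subset\kappa\subset\grt$. Consequently, by \eqref{DD}, the sequence
$$0\longrightarrow\gm\longrightarrow\Lo^+\overset{\Res}{\longrightarrow}\Or$$
is exact.
\end{thm}

In \cite[Theorem 11.6]{Anat} this sequence is deduced from two conjectures, namely $\gm=\dmr$ and the conjecture of \S\ref{intropls} below. Unconditionally, expansions in the $\psi$'s were computed in low weights \cite[\S11]{Anat}, and expansions in a related family up to depth four \cite{Sigma}. There is also a decomposition of zeta elements in genus one \cite{HM,MMV,DDD}, whose relation to $\Lo$ was left open in \cite[\S11.3]{Anat}. The papers \cite{MT,FHK,Ka} compare Brown's constructions with those of Ecalle \cite{Ec}; in particular, \cite{FHK} identifies $\psi_{2n+1}$ with a value of Ecalle's singulator.

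The link with genus one is as follows. Let $\uu$ be the Lie algebra generated by the geometric derivations $\eps_0,\eps_4,\eps_6,\ldots$ of the free Lie algebra on $a,b$. We define an embedding $\mu$ of derivations into series with poles, and show that
$$\psi_{-1}=\mu(\eps_0)\ ,\qquad \psi_{2n+1}=\tfrac12\,\mu\big(\ad(N)^{2n}K\big)\ .$$
Here $N$ is the logarithm of the monodromy of the Tate curve, and $K$ is a single explicit derivation. Hats will denote completions.

\begin{thm}\label{thmstructure}
\emph{(1)} The map $\mu$ induces an isomorphism $\uh\cong\Lh$, and the depth-graded Lie algebra of $\Lo$ is $\uu$.

\emph{(2)} A complete set of relations between the generators of $\Lo$ is
$$\ad(\psi_{-1})^{2n+1}\psi_{2n+1}=0\qquad(n\geq1)\ .$$
\end{thm}

Part (2) answers the question in \cite[Remark 10.12]{Anat}. The relations in $\uu$ which come from cusp forms therefore lift to $\Lh$, but not to $\Lo$.

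\subsection{Associators}
An analogous expansion for associators was predicted in \cite{Anat} and carried out in depths $\leq3$ in \cite[\S7]{Sigma}. We obtain one in all depths. Definition \ref{defGamma} attaches to a series $F(e_0,e_1)$ an explicit series with poles $\Gamma(F)$. Its depth $d$ component, in all weights at once, involves only the finitely many coefficients of $F$ of \emph{weight} $\leq d$.

\begin{thm}\label{thmassoc}
A group-like series $F\in\Q\langle\langle e_0,e_1\rangle\rangle$ without linear terms is an associator, normalised as in \S\ref{sectassoc}, if and only if
$$F=\exp(f)\circ\Gamma(F)$$
for some $f$ in the positive weight part $\Lh_{>0}$ of $\Lh$. In that case $f$ and $F$ determine each other.
\end{thm}

The base point has to depend on $F$: an orbit of $\exp(\Lh_{>0})$ contains at most one associator (remark \ref{remorbit}).

\subsection{The linearised equations}\label{intropls}
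Let $\pls$ be the Lie algebra of solutions to the linearised double shuffle equations with denominator $x_1(x_2-x_1)\cdots(x_d-x_{d-1})x_d$. Its subalgebra generated in depth one is $\uu^\eps=\uu\oplus\Q\eps_2$. Conjectures 3 and 4 of \cite{Anat}, which are equivalent and are proved there in depths $\leq3$, assert that $\pls=\uu^\eps$.

\begin{thm}\label{thmpls}
The weight $w$ part of $\{\gm,\gm\}$ embeds into the part of $\pls/\uu^\eps$ of weight $w$ and depth $w$. Hence $\pls\neq\uu^\eps$ in depth $8$ and in every depth $\geq10$.
\end{thm}

These counterexamples are rational functions of degree zero. We do not know whether $\pls=\uu^\eps$ in positive degrees. If so, the induction proving \cite[Theorem 11.6]{Anat} gives $\dmr\subset\kappa$, and theorem \ref{thmanatomy} then gives Zagier's conjecture $\gm=\dmr$. That conjecture is not proved here.

The equality \eqref{DD} is used only for the last assertion of theorem \ref{thmanatomy} and for theorem \ref{thmassoc}. Two self-contained arguments are postponed to part III.

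\bigskip
\begin{center}\textbf{I. Preliminaries}\end{center}

\section{Power series with poles}

\subsection{The algebra $\A$}
Set $\A_r=\Q[[y_0,\ldots,y_r]][(y_i-y_j)^{-1}:i<j]$ and $\A=\prod_{r\geq0}\A_r$. The product of $f\in\A_r$ and $h\in\A_s$ is
$$(fh)(y_0,\ldots,y_{r+s})=f(y_0,\ldots,y_r)\,h(y_r,\ldots,y_{r+s})\ .$$
The depth filtration is $\dd^d\A=\prod_{r\geq d}\A_r$. An element $f$ has weight $w$ if each component $f^{(r)}$ is homogeneous of degree $w-r$. All operations below are compatible with sums of homogeneous components.

Putting $e_0=y_0\in\A_0$ and $e_1=1\in\A_1$ identifies $\Q\langle\langle e_0,e_1\rangle\rangle$ with the elements without poles. Putting $x_i=y_i-y_0$ embeds $\Or$ in $\dd^1\A$. Since
\begin{equation}\label{ade0}
[e_0,f]^{(r)}=(y_0-y_r)f^{(r)}\ ,
\end{equation}
the operator $\ad(e_0)$ is bijective on $\dd^1\A$.

\subsection{The Ihara action}
For $f\in\A_r$ with $r\geq1$, and $h\in\A_s$, put
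$$\partial_fh=\sum_{i=0}^sf(y_i,\ldots,y_{i+r})\Big[h(y_0,\ldots,y_{i-1},y,y_{i+r+1},\ldots,y_{r+s})\Big]_{y=y_{i+r}}^{y=y_i}\ .$$
The Leibniz rule for differences shows that, for $f\in\dd^1\A$, this defines a derivation of $\A$. It satisfies $\partial_fe_0=[e_0,f]$ and $\partial_fe_1=0$. Set
$$f\circ h=\partial_fh+fh\ ,\qquad\{f,h\}=f\circ h-h\circ f\ .$$
A solution of the shuffle equations modulo products satisfies $f(y_0,\ldots,y_r)=(-1)^{r+1}f(-y_r,\ldots,-y_0)$. For such $f$ these formulae agree with \cite[\S6.3]{Anat}.

With the signs of \cite{Anat}, $\grt$ consists of the $\phi(e_0,e_1)$ such that $\phi(x,-y)$ lies in Drinfeld's $\grt_1$. For example, $\sigma_3=[e_0,[e_0,e_1]]+[e_1,[e_1,e_0]]$.

\subsection{Special elements}\label{sectpsi}
Define $G,G'\in1+\dd^1\A$ by
$$G^{(r)}=\prod_{i=1}^r(y_i-y_0)^{-1}\ ,\qquad G'^{(r)}=\prod_{i=0}^{r-1}(y_i-y_r)^{-1}\ .$$
By \eqref{ade0}, $e_0G=G(e_0-e_1)$ and $G'e_0=(e_0-e_1)G'$. So $GG'$ commutes with $e_0$, whence $G'=G^{-1}$ and
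\begin{equation}\label{Gconj}
G^{-1}e_0G=e_0-e_1\ .
\end{equation}
Let $E_n=G^{-1}\big(\ad(e_0)^{2n}e_1\big)G$ and $D_n=\ad(e_0)^{2n}(Ge_1G^{-1})$. Brown's elements are
\begin{equation}\label{psidef}
\psi_{-1}^{(d)}=\frac{(\log G)^{(d)}}{x_d}\ ,\qquad
2\psi_{2n+1}^{(d)}=E_n^{(d)}+D_n^{(d)}+\frac{(e_1D_n-D_ne_1)^{(d)}}{x_d}\quad(n\geq1)\ .
\end{equation}
Indeed, expanding the logarithm gives the sum over vines in \cite[Definition 10.7]{Anat}, and expanding the four terms on the right gives, in order, the four sums in \cite[Definition 10.1]{Anat}.\footnote{The third sum is printed there with the opposite sign. The sign in \eqref{psidef} is the one which gives the formula for $\psi^{(2)}_{2n+1}$ in \cite[\S10.1]{Anat}. It is used in the proofs of \cite[\S\S17--18]{Anat}, and agrees with the formula for the singulator in \cite[\S1.3]{FHK}.} We use the inclusion $\Lo\subset\pdmr$ from \cite[Theorem 10.11]{Anat}. We write $\Lh_w$ for the depth completion of the weight $w$ part $\Lo_w$, and $\Lh=\prod_w\Lh_w$.

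\section{Geometric derivations}

\subsection{Definitions}
Let $\LL$ be the completed free Lie algebra on $a,b$, inside $\U=\Q\langle\langle a,b\rangle\rangle$, and put $t=[a,b]$. The degree in $a$ is called the \emph{weight}, and the degree in $b$ the \emph{depth}. The depth filtration is again written $\dd$. Let $\der$ be the Lie algebra of continuous derivations of $\LL$ which kill $t$. It contains $\sll_2$, spanned by
$$\eps_0:(a,b)\mapsto(b,0)\ ,\qquad\ff:(a,b)\mapsto(0,a)\ ,\qquad\mathfrak h:(a,b)\mapsto(a,-b)\ .$$
The operator $\ad(\mathfrak h)$ is multiplication by weight minus depth.

In a free Lie algebra, the centraliser of a generator is the line it spans. Therefore an element of $\der$ which kills $a$ is a multiple of $\ff$. In particular, the elements of $\der$ of weight $\geq2$ lie in $\dd^1\der$.

Tsunogai's derivation $\eps_{2n}\in\der$, of weight $2n-1$ and depth $1$, is defined by $\eps_{2n}(a)=\ad(a)^{2n}b$; see \cite[\S12.1]{Anat}. The element $\eps_2=-\ad(t)$ is central. For $n\geq1$, the bracket $[\ff,\eps_{2n}]$ has weight $2n$ and depth $0$, so it vanishes. Thus $\eps_{2n}$ generates an irreducible $\sll_2$-module with basis $\ad(\eps_0)^k\eps_{2n}$, $0\leq k\leq2n-2$. These modules, for $n\geq2$, generate an $\sll_2$-stable Lie algebra $\uu_{>0}$ of positive weights, and $\uu=\Q\eps_0\oplus\uu_{>0}$. Put
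$$\bb=\sll_2\oplus\Q\eps_2\oplus\uh_{>0}\ \subset\ \der\ .$$

\begin{lem}\label{lemweightone}
An element $\delta\in\der$ of weight one is determined by $\delta(b)$, and lies in $\Q\ff\oplus\Q\eps_2\oplus\uh_{>0}$.
\end{lem}

\begin{proof}
The first claim follows from $[\delta a,b]+[a,\delta b]=0$. For the second we may assume that $\delta(b)=\ad(b)^ka$. Encode the word $b^iab^jab^l$ by $z_0^iz_1^jz_2^l$. Then $[a,\delta b]$ becomes $(z_1-z_2)^k-(z_0-z_1)^k$, while $[\delta a,b]$ is divisible by $z_0-z_2$. So $k=2n$ is even. Hence $\delta$ is proportional to $\ff$ if $n=0$, and to the non-zero element $\ad(\eps_0)^{2n-2}\eps_{2n}$ otherwise.
\end{proof}

\subsection{Zeta elements in genus one}
Put $g=e^b$, let $S=e^{\ad(b)}$ be conjugation by $g$, and set
\begin{equation}\label{udef}
u=\frac{\ad(b)}{e^{\ad(b)}-1}\,a\ ,\qquad\hbox{so that}\qquad Su=u-t\ .
\end{equation}
The substitution $(e_0,e_1)\mapsto(u,t)$ is Hain's morphism \cite[\S3.3]{Sigma}. The following result is due to Hain and Matsumoto \cite{HM} and Brown \cite[Theorem 20.4]{MMV}; see also \cite[\S1.3]{DDD}, where the roles of $a$ and $b$ are exchanged.

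\begin{thm}\label{thmHM}
For $\sigma\in\gm$ of weight $w$ there is a derivation $\tilde\sigma\in\der$ of weight $w$ such that $\tilde\sigma(u)=[u,\sigma(u,t)]$ and $[\tilde\sigma,\bb]\subset\bb$.
\end{thm}

Since $[\mathfrak h,\tilde\sigma]\in\bb$, every component of $\tilde\sigma$ of depth $\neq w$ lies in $\uu_{>0}$. Writing $z_\sigma$ for the component of depth $w$, we have
\begin{equation}\label{sigmadecomp}
\tilde\sigma=\xi_\sigma+z_\sigma\ ,\qquad\xi_\sigma\in\uh_{>0}\ .
\end{equation}

\bigskip
\begin{center}\textbf{II. Anatomical decompositions}\end{center}

\section{The Lie algebra $\Lo$}

\subsection{From derivations to rational functions}
Allowing poles makes it possible to invert Hain's morphism. The construction below is close to Schneps' elliptic interpretation of Ecalle's mould $pal$ \cite{Sch}.

Since $\U=\Q\langle\langle u,b\rangle\rangle$, there is a weight-preserving homomorphism
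$$\iota:\U\longrightarrow\A\ ,\qquad\iota(u)=e_0\ ,\quad\iota(b)=-\log G\ .$$
By \eqref{Gconj} and \eqref{udef}, $\iota(t)=e_1$. Moreover
\begin{equation}\label{iotalead}
\iota(a^{k_0}b\,a^{k_1}\cdots b\,a^{k_r})\equiv\frac{y_0^{k_0}\cdots y_r^{k_r}}{(y_0-y_1)\cdots(y_{r-1}-y_r)}\pmod{\dd^{r+1}}\ .
\end{equation}
Thus $\iota$ is \emph{strict}: $\iota(x)\in\dd^r$ if and only if $x\in\dd^r$. For $\delta\in\dd^1\der$, define $\mu(\delta)\in\dd^1\A$ by
$$[e_0,\mu(\delta)]=\iota(\delta u)\ .$$
For example, $\mu(\tilde\sigma)=\sigma$.

\begin{lem}\label{lemmu}
We have $\partial_{\mu(\delta)}\,\iota=\iota\,\delta$. The map $\mu$ is a strict, hence injective, morphism of Lie algebras, and preserves the weight.
\end{lem}

\begin{proof}
The map $\Delta=\partial_{\mu(\delta)}\iota-\iota\delta$ is a derivation along $\iota$ which kills $u$ and $t$. Applying it to $gu=(u-t)g$ gives $\Delta(g)e_0=(e_0-e_1)\Delta(g)$. The component of lowest depth of $\Delta(g)\in\dd^1\A$ therefore commutes with $e_0$. So $\Delta(g)=0$, and $\Delta=0$. If $f=\mu(\delta)$ and $f'=\mu(\delta')$, it follows that
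$$\iota([\delta,\delta']u)=\partial_f[e_0,f']-\partial_{f'}[e_0,f]=[e_0,\{f,f'\}]\ .$$
Finally, if $\delta_r$ is the first non-zero component of $\delta$, then $\delta u\equiv\delta_r(a)\neq0$ modulo $\dd^{r+1}$. Strictness follows from that of $\iota$.
\end{proof}

By \eqref{ade0} and \eqref{iotalead}, the map induced by $\mu$ on depth-graded pieces is the one used in \cite[\S12.2]{Anat} to embed $\uu^\eps$ in $\pls$.

\subsection{Two derivations of weight one}
For a derivation $\delta$ of $\LL$ we have
$$g^{-1}\delta(g)=\frac{1-S^{-1}}{\ad(b)}\,\delta(b)\ .$$
Hence $P=\delta(u)$ and $X=g^{-1}\delta(g)$ may be prescribed freely in $\LL$, and they determine $\delta$. For $x\in\LL$,
\begin{equation}\label{deltaS}
\delta(Sx)=S(\delta x+[X,x])\ .
\end{equation}
Since $t=u-Su$, we conclude that $\delta\in\der$ if and only if
\begin{equation}\label{criterion}
P-S^{-1}P=[u,X]\ .
\end{equation}

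\begin{defn}
Let $N$ be the derivation with $P=0$ and $X=u$. Let $K$ be the derivation with
$$P=[u,St]+[Su,S^{-1}t]\ ,\qquad X=St-t+S^{-1}t-S^{-2}t\ .$$
For $m\geq0$, put $K_m=\ad(N)^mK$.
\end{defn}

The derivation $N$ is the usual logarithm of the Dehn twist \cite{En1,HM}, and clearly satisfies \eqref{criterion}. So does $K$, since $Su=u-t$ and $S^{-1}u=u+S^{-1}t$ give
$$P-S^{-1}P=[u,St]+[u-t,S^{-1}t]-[u+S^{-1}t,t]-[u,S^{-2}t]=[u,X]\ .$$
Both derivations have weight one. We have $N(b)\equiv a\pmod{\dd^1}$, and
\begin{equation}\label{Kb}
K(b)=\ad(b)(St+S^{-1}t)=-2\cosh(\ad\,b)\,\ad(b)^2a\ .
\end{equation}
By lemma \ref{lemweightone}, $N-\ff$ and $K$ lie in $\Q\eps_2\oplus\uh_{>0}$. Therefore
\begin{equation}\label{Kgeom}
K_m\in\uh_{>0}\qquad\hbox{for all }m\geq1\ .
\end{equation}

\begin{thm}\label{thmpsi}
We have $\mu(\eps_0)=\psi_{-1}$, and $\mu(K_{2n})=2\psi_{2n+1}$ for all $n\geq1$.
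\end{thm}

\begin{proof}
Since $\eps_0(u)=b$, we have $\iota(\eps_0u)=-\log G=[e_0,\psi_{-1}]$.

The derivation $N$ kills $u$, $t$ and $Su$. By \eqref{deltaS}, applied to $t$ and $S^{-1}t$,
$$N(St)=[Su,St]\ ,\qquad N(S^{-1}t)=-[u,S^{-1}t]\ .$$
As $N(u)=0$, we obtain
$$K_m(u)=N^m(Ku)=[u,\,S\,\ad(u)^mt]+(-1)^m[Su,\,\ad(u)^mS^{-1}t]\ .$$
Now apply $\iota$, which turns $S$ into $x\mapsto G^{-1}xG$. This gives
$$\iota(K_{2n}u)=[e_0,E_n]+[e_0-e_1,D_n]\ .$$
By \eqref{ade0} and \eqref{psidef}, the right-hand side is $2[e_0,\psi_{2n+1}]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmstructure} (1)]
By \eqref{Kgeom} and theorem \ref{thmpsi}, $\Lo\subset\mu(\uh)$. Both $\psi_{2n+1}$ and $\mu(\eps_{2n+2})$ begin with $x_1^{2n}$, so $\frac12K_{2n}\equiv\eps_{2n+2}\pmod{\dd^2}$.

Let $\xi\in\uh\cap\dd^r$ have weight $w$. Its depth $r$ component is a linear combination of brackets of $r$ of the elements $\eps_0,\eps_4,\eps_6,\ldots$. Subtracting the same combination of brackets of $\eps_0,\frac12K_2,\frac12K_4,\ldots$ leaves an element of $\uh\cap\dd^{r+1}$. By induction, $\mu(\xi)\in\Lo_w+\dd^d$ for every $d$. Both assertions follow, since $\mu$ is strict.
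\end{proof}

Part (2) is proved in \S\ref{sectfree}.

\section{Anatomy of the motivic Lie algebra}

\subsection{The exact sequence}
Let $\tg_4$ be the Lie algebra with generators $T_{ij}=T_{ji}$, for distinct $i,j\in\{0,1,2,3\}$, and relations $[T_{ij},T_{kl}]=[T_{ij},T_{ik}+T_{jk}]=0$ for distinct indices. For a Lie polynomial $\varphi(x,y)$, put
\begin{multline*}
\Pi(\varphi)=\varphi(T_{01},T_{12}+T_{13})-\varphi(T_{01}+T_{02},T_{13}+T_{23})\\+\varphi(T_{02}+T_{12},T_{23})-\varphi(T_{01},T_{12})\ .
\end{multline*}
The pentagon equation is $\Pi(\varphi)=\varphi(T_{12},T_{23})$. By Furusho's theorem \cite[Theorem 3]{Fu}, its homogeneous solutions of degree $\geq3$ lie in $\grt_1$.

\begin{prop}\label{proppentagon}
Let $\phi(e_0,e_1)$ be a Lie polynomial of weight $w\geq2$, and let $f\in\Lh_w$.

\emph{(1)} If $\phi\equiv f\pmod{\dd^w}$, then $\phi(x,-y)$ satisfies the pentagon equation.

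\emph{(2)} If $\phi\equiv f\pmod{\dd^{w+1}}$, then $\phi=0$.
\end{prop}

The proof is given in \S\ref{sectpentagon}. For $\phi\in\gm$, part (2) amounts to the known genus one case of Oda's conjecture \cite{Ta}; see \cite{Saad} for this formulation.

\begin{proof}[Proof of theorem \ref{thmanatomy}]
Let $\sigma\in\gm$ have weight $w$. Applying $\mu$ to \eqref{sigmadecomp} gives
\begin{equation}\label{sigmamu}
\sigma=\mu(\xi_\sigma)+\mu(z_\sigma)\ ,\qquad\mu(\xi_\sigma)\in\Lh_w\ ,\quad\mu(z_\sigma)\in\dd^w\ .
\end{equation}
Choose $f\in\Lo_w$ congruent to $\mu(\xi_\sigma)$ modulo $\dd^w$. A Lie polynomial of weight $w\geq2$ has no terms of depth $\geq w$, so $\sigma=f^+$. Hence $\sigma\in\kappa$.

Conversely, let $\phi=f^+\in\kappa$ be non-zero of weight $w$. Then $w\geq3$, because $f^+$ lives in depths $<w$ and the depth one part of $\uu$ has odd weights. The shuffle equations are homogeneous for the depth, so they hold for $\phi$. Since $\phi$ has no poles, it is a Lie polynomial \cite[Corollary 4.7]{Anat}. Proposition \ref{proppentagon} (1) and Furusho's theorem give $\phi\in\grt$.
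\end{proof}

\subsection{The linear terms}
One family of coefficients can be given in closed form. Define the Euler numbers by $1/\cosh x=\sum_k\mathsf E_{2k}x^{2k}/(2k)!$.

\begin{cor}
Every zeta element $\sigma=\sigma_{2n+1}$ with $\sigma^{(1)}=x_1^{2n}$ is the truncation of an $f\in\Lo$ such that
$$f\equiv\sum_{k=0}^{n-1}\frac{\mathsf E_{2k}\,(2n)!}{(2k)!\,(2n+2k)!}\ \ad(\psi_{-1})^{2k}\psi_{2n+2k+1}\pmod{\{\Lo_{>0},\Lo_{>0}\}}\ .$$
\end{cor}

\begin{proof}
Identify the $\sll_2$-module generated by $\eps_{2k+2}$ with the forms of degree $2k$ in variables $\alpha,\beta$, so that $\eps_{2k+2}=\alpha^{2k}$, $\ad(\eps_0)=\beta\partial_\alpha$ and $\ad(\ff)=\alpha\partial_\beta$. Conjugating by $(a,b)\mapsto(b,-a)$ shows that $\beta^{2k}$ sends $b$ to $-\ad(b)^{2k+2}a$. So $K=2\cosh\beta$ by \eqref{Kb}.

Now work in the abelianisation of $\uh_{>0}$, on which $N$ acts as $\ff$. There $\frac12K_{2m}=\alpha^{2m}\cosh\beta$, so the displayed sum corresponds to $\alpha^{2n}$ modulo $\dd^{2n+1}$. On the other hand, $[N,\tilde\sigma]$ kills $u$ and lies in $\dd^1\der$, so it is zero. Thus $[N,\xi_\sigma]\in\dd^{2n}$, and the classes of the components of $\xi_\sigma$ of depth $\leq2n$ are killed by $\ff$. Those of depth $>1$ therefore vanish, and $\xi_\sigma$ also has class $\alpha^{2n}$ modulo $\dd^{2n+1}$. Conclude by theorem \ref{thmstructure} (1).
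\end{proof}

This recovers the coefficients $-\frac1{60}$, $-\frac1{112}$, $\frac1{24192}$, $-\frac1{180}$ and $-\frac1{264}$ computed in \cite[\S\S11.4--11.5]{Anat}.

\subsection{Non-geometric solutions of the linearised equations}

\begin{proof}[Proof of theorem \ref{thmpls}]
An element $\sigma\in\gm$ of weight $w$ satisfies the stuffle equations modulo products after adding a constant in depth $w$, which is proportional to the coefficient of $\sigma^{(1)}$ \cite{R}. If $\sigma\in\{\gm,\gm\}$ this coefficient is zero, so $\sigma\in\pdmr$. By \eqref{sigmamu}, $\mu(z_\sigma)\in\pdmr\cap\dd^w$. Its depth $w$ component $\bar z_\sigma$ therefore solves the linearised equations. By \eqref{ade0} and \eqref{iotalead} it has the required denominator, so $\bar z_\sigma\in\pls$.

The map $\sigma\mapsto\bar z_\sigma$ is linear. If $\bar z_\sigma$ comes from $\uu^\eps$, then $z_\sigma\in\uu$, so $\sigma\in\Lh_w$. Proposition \ref{proppentagon} (2) then gives $\sigma=0$. Finally, $\gm$ is free, so $\{\sigma_3,\sigma_{w-3}\}\neq0$ for even $w\geq8$, and $\{\sigma_3,\{\sigma_3,\sigma_{w-6}\}\}\neq0$ for odd $w\geq11$.
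\end{proof}

That the components of $\tilde\sigma$ satisfy the linearised equations up to constants is known from \cite{Sch}; compare \cite[\S15.4]{Anat}. The point above is that the constants disappear on commutators, whereas the classes modulo $\uu^\eps$ do not.

\section{Anatomy of associators}\label{sectassoc}

In this section scalars are extended to $\C$ when necessary. We call $F$ an \emph{associator} if $F(e_0,e_1)=\Phi(e_0,-e_1)^{-1}$, where $\Phi$ is a Drinfeld associator with parameter $1$. In particular $\Phi(Y,X)=\Phi(X,Y)^{-1}$, and
\begin{equation}\label{hexagon}
e^{\pm X/2}\Phi(Z,X)e^{\pm Z/2}\Phi(Y,Z)e^{\pm Y/2}\Phi(X,Y)=1\quad\hbox{if }X+Y+Z=0\ .
\end{equation}
Write $\exp(f)\circ F=F+f\circ F+\frac12f\circ(f\circ F)+\cdots$. By \cite{Dr}, rational associators exist, and the associators form a torsor under $\exp(\widehat{\grt})$ for this action.

\subsection{The base point}
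For $F\in1+\dd^1\A$, put $\mathsf A(F)=F^{-1}e^{e_0}F$. The equation $\mathsf A(F)=C$, for $C\in e^{e_0}+\dd^1\A$, reads
\begin{equation}\label{recursion}
(e^{y_0}-e^{y_d})F^{(d)}=\sum_{i<d}F^{(i)}C^{(d-i)}\qquad(d\geq1)\ .
\end{equation}
So $\mathsf A$ is a bijection from $1+\dd^1\A$ to $e^{e_0}+\dd^1\A$, and remains one modulo each $\dd^d$.

The operator $f\circ$ commutes with left multiplication by $e_0$, and satisfies $f\circ(hh')=(f\circ h)h'+h\,\partial_fh'$. Applying its exponential to $e^{e_0}F=F\mathsf A(F)$ gives
\begin{equation}\label{intertwine}
\mathsf A(\exp(f)\circ F)=e^{\partial_f}\mathsf A(F)\ .
\end{equation}

\begin{defn}\label{defGamma}
Let $F(e_0,e_1)$ be group-like without linear terms. Put
$$v=\frac{\ad(a)}{1-e^{-\ad(a)}}\,b\ ,\qquad C_F=e^{t/4}\,F(v,t)^{-1}\,e^a\,F(t-v,t)\,e^{t/4}\ .$$
Let $\Gamma(F)\in1+\dd^1\A$ be the solution of $\mathsf A(\Gamma(F))=\iota(C_F)$ given by \eqref{recursion}.
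\end{defn}

Both $v$ and $t$ lie in $\dd^1$. Hence $\Gamma(F)^{(d)}$ depends only on the terms of $F$ of weight $\leq d$. For example,
$$\Gamma(F)^{(1)}=\frac1{2x_1}-\frac14\coth\frac{x_1}2$$
for every $F$, which is the generating series of the normalised even zeta values. The construction is in the spirit of Ecalle's treatment of the powers of $\pi$ by his moulds $pal$ and $tal$ \cite{Ec}.

\subsection{The modular transformation}
Following Enriquez \cite{En1}, put
$$A_F=F(u,t)^{-1}e^uF(u,t)\ ,\qquad B_F=e^{-t/2}F(t-u,t)^{-1}\,g\,F(u,t)\ .$$
Then $\iota(A_F)=\mathsf A(F)$. The logarithms of $A_F$ and $B_F$ have linear terms $a$ and $b$, so they generate $\LL$ freely. Let $\Sigma_F$ be the automorphism of $\LL$ such that
$$\Sigma_F(A_F,B_F)=(B_F^{-1},\,B_FA_FB_F^{-1})\ .$$
Let $\mathcal B=SL_2\ltimes\exp(\Q\eps_2\oplus\uh_{>0})$ be the closed connected subgroup of $\mathrm{Aut}\,\LL$ with Lie algebra $\bb$.

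We need three properties of the elliptic KZB associator $e(\tau)=(A(\tau),B(\tau))$, a pair of group-like series depending holomorphically on $\tau$ in the upper half-plane. They are proved in \cite{En1} and collected in \cite[\S1.2]{En2}, whose variables are $x=b/2\pi i$ and $y=-a$.
\begin{enumerate}
\item[(i)] $\partial_\tau e(\tau)=\omega(\tau)e(\tau)$, where $\omega(\tau)\in\der$ has weight one.
\item[(ii)] $e(-1/\tau)=\gamma_\tau\big(B(\tau)^{-1},B(\tau)A(\tau)B(\tau)^{-1}\big)$, with $\gamma_\tau\in SL_2(\C)\times\exp(\C\eps_2)$.
\item[(iii)] If $F$ is the normalised KZ associator, each coefficient of $e(\tau)-e^{\tau N}(A_F,B_F)$ decays exponentially as $\tau\to i\infty$.
\end{enumerate}
In (iii), note that $e^{\tau N}$ fixes $u,t$ and sends $g$ to $ge^{\tau u}$.

\begin{lem}\label{lemSigma}
For every associator $F$, the automorphism $\Sigma_F$ lies in $\mathcal B$.
\end{lem}

\begin{proof}
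First let $F$ be the KZ associator. By (i) and lemma \ref{lemweightone}, the $e(\tau)$ lie in a single $\mathcal B(\C)$-orbit. The coefficients of $e^{-\tau N}$ are polynomials in $\tau$, so $e^{-\tau N}e(\tau)$ tends to $(A_F,B_F)$ by (iii). The group $\mathrm{Aut}\,\LL$ acts simply transitively on generating pairs, and $\mathcal B$ is closed in it. Hence $e(\tau)=h_\tau(A_F,B_F)$ with $h_\tau\in\mathcal B(\C)$. By (ii), $\Sigma_F=h_\tau^{-1}\gamma_\tau^{-1}h_{-1/\tau}\in\mathcal B(\C)$.

Next, for any associator $F$, eliminate $\Phi(Z,X)$ from the two equations \eqref{hexagon} with $(X,Y,Z)=(u,-t,t-u)$. This gives
$$F(t-u,t)^{-1}e^{u-t}F(t-u,t)=e^{-t/2}A_Fe^{-t/2}\ ,$$
that is, $B_FA_FB_F^{-1}=e^{-t}A_F$. This equation determines $B_F\in1+\dd^1\U$ from $A_F$. Indeed, $\iota(A_F)$ is conjugate to $e^{e_0}$, which commutes with no non-zero element of $\dd^1\A$.

If $F'=\exp(\sigma)\circ F$ with $\sigma$ in the completion of $\gm\otimes\C$, then $A_{F'}=e^{\tilde\sigma}A_F$ by \eqref{intertwine} and lemma \ref{lemmu}. Hence also $B_{F'}=e^{\tilde\sigma}B_F$, and so $\Sigma_{F'}=e^{\tilde\sigma}\Sigma_Fe^{-\tilde\sigma}$. By theorem \ref{thmHM}, $e^{\tilde\sigma}$ normalises $\mathcal B$. By \eqref{DD}, every associator is obtained in this way from the KZ associator.
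\end{proof}

\subsection{Proof of theorem \ref{thmassoc}}
By theorem \ref{thmstructure} (1), lemma \ref{lemmu} and \eqref{intertwine}, the equation in the theorem is equivalent to
\begin{equation}\label{AC}
A_F=e^\xi C_F\ ,\qquad\hbox{where }f=\mu(\xi)\ ,\quad\xi\in\uh_{>0}\ .
\end{equation}

Suppose that $F$ is a rational associator, and let $\theta\in SL_2$ be $(a,b)\mapsto(b,-a)$. The automorphism $\theta\Sigma_F$ is rational, has trivial linear part, and lies in $\mathcal B$ by lemma \ref{lemSigma}. Since $\theta(u)=v$, we have $C_F=e^{t/4}\theta(B_F^{-1})e^{-t/4}$. Also $\theta(B_F^{-1})=\theta\Sigma_F(A_F)$. Therefore
$$A_F=e^{\xi+c\eps_2}C_F\qquad\hbox{for some }\xi\in\uh_{>0}\ ,\ c\in\Q\ .$$
To find $c$, compare the coefficients of $\eps_2(a)=[a,t]$ in the logarithms. This coefficient vanishes in $\log A_F$, which agrees with $u$ in total degrees $\leq3$. It vanishes in $\log C_F$, because $C_F\equiv e^{t/4}e^ae^{t/4}\pmod{\dd^2}$. As $\xi$ raises the total degree by at least $4$, we get $c=0$, which proves \eqref{AC}.

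Conversely, suppose that $F$ satisfies \eqref{AC}. We show by induction on $w\geq2$ that some rational associator $F'$ agrees with $F$ in weights $<w$. For $w=2$ any $F'$ will do. Given $F'$, the weight $w$ part $\phi$ of $F-F'$ is a Lie polynomial, because both series are group-like. We have $C_F\equiv C_{F'}\pmod{\dd^w}$. Applying \eqref{AC} to $F$ and to $F'$ gives $A_F\equiv e^\eta A_{F'}\pmod{\dd^w}$ for some $\eta\in\uh_{>0}$. Equivalently,
$$F\equiv\exp(h)\circ F'\pmod{\dd^w}\ ,\qquad h=\mu(\eta)\in\Lh_{>0}\ .$$
Modulo $\dd^w$, the terms of lowest weight of $\exp(h)\circ F'-F'$ and of $h$ coincide. Hence $\phi$ is congruent to the weight $w$ part of $h$, so $\phi\in\kappa\subset\grt$. The associator $\exp(\phi)\circ F'$ agrees with $F$ in weights $\leq w$. This completes the induction, and $F$ is an associator.

Finally, $F$ determines $\xi$. For if $\eta\in\uh_{>0}$ and $e^\eta$ fixes $C_F$, the first component of $\eta$ kills $a$, so $\eta=0$. And $f$ determines $F$ recursively: the weight $w$ part of $F$ has depth $<w$, so it can be read off from $\exp(f)\circ\Gamma(F)$ modulo $\dd^w$, which involves $F$ only in weights $<w$.\qed

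\begin{rem}\label{remorbit}
Suppose that $F$ and $\exp(f)\circ F$ are both associators, with $0\neq f\in\Lh_{>0}$. The lowest weight part of $f$ is then a non-zero Lie polynomial of weight $\geq2$, contrary to proposition \ref{proppentagon} (2). So $\Gamma(F)$ cannot be replaced in theorem \ref{thmassoc} by a series independent of $F$.
\end{rem}

\bigskip
\begin{center}\textbf{III. Proofs}\end{center}

\section{Proof of the pentagon equation}\label{sectpentagon}

\subsection{Three points on an elliptic curve}
Let $\tg$ be the reduced elliptic braid Lie algebra on three strands \cite{CEE}. It has generators $a_i$, $b_i$, $t_{ij}=t_{ji}$ and the following relations, where $\{i,j,k\}=\{1,2,3\}$:
\begin{enumerate}
\item[(R1)] $[a_i,t_{jk}]=[b_i,t_{jk}]=0$ and $[a_i,b_i]=t_{ij}+t_{ik}$;
\item[(R2)] $a_1+a_2+a_3=0$ and $[a_i,a_j]=0$;
\item[(R3)] $[a_i,b_j]+t_{ij}=0$;
\item[(R4)] $b_1+b_2+b_3=0$;
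\item[(R5)] $[b_i,b_j]=0$.
\end{enumerate}
We give $a_i$, $b_i$, $t_{ij}$ weight and depth $(1,0)$, $(0,1)$, $(1,1)$, and pass to completions without changing notation. Write $x\mapsto x_i$ for the morphism $\LL\to\tg$ sending $a,b$ to $a_i,b_i$. The relations give
\begin{equation}\label{flip}
\ad(a_i)^mt_{ij}=(-\ad\,a_j)^mt_{ij}\ ,\qquad\ad(b_i)^mt_{ij}=(-\ad\,b_j)^mt_{ij}\ .
\end{equation}
The next three lemmas belong to the theory of \cite{CEE,En1}. We include direct proofs in our conventions.

\begin{lem}\label{lemfibre}
The elements $a_i,b_i,t_{ij}$ freely generate a Lie subalgebra $\kk_i$, which is an ideal and does not depend on $j$. The quotient $\tg/\kk_i$ is free on $a_j,b_j$.
\end{lem}

\begin{proof}
By symmetry take $(i,j)=(1,3)$, and put $s=t_{13}$. In $\tg$ we have
\begin{align*}
[a_3,a_1]&=0\ ,&[a_3,b_1]&=-s\ ,&[a_3,s]&=-[a_1,s]\ ,\\
[b_3,a_1]&=s\ ,&[b_3,b_1]&=0\ ,&[b_3,s]&=-[b_1,s]\ .
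\end{align*}
These six relations present a semi-direct product of the free Lie algebras on $a_1,b_1,s$ and on $a_3,b_3$. Conversely, in this semi-direct product define $a_2,b_2$ by (R2) and (R4), and put $t_{12}=[a_1,b_1]-s$, $t_{23}=[a_3,b_3]-s$. Then $[a_3,t_{12}]=-[a_1,s]+[a_1,s]=0$ and $[b_3,t_{12}]=[s,b_1]+[b_1,s]=0$. The same holds with $1$ and $3$ exchanged, and the other relations follow by substitution. So the semi-direct product is $\tg$.
\end{proof}

In particular, the centralisers of $a_i$ and $b_i$ in $\kk_i$ are $\Q a_i$ and $\Q b_i$.

\begin{lem}\label{lemextend}
Every $\xi\in\uh$ induces a derivation of $\tg$ with $\xi(t_{ij})=0$ and $\xi(x_i)=(\xi x)_i$ for all $x\in\LL$.
\end{lem}

\begin{proof}
The property is stable under brackets and limits, and is immediate for $\eps_0$. Let $\xi=\eps_{2n}$ with $n\geq1$. The formulae define a derivation of the free Lie algebra on the generators of $\tg$. For $r$ in the ideal of relations, let $o(r)\in\tg$ be the image of $\xi(r)$; it has positive depth. Since $o([x,r])=[x,o(r)]$, the kernel of $o$ is an ideal. It clearly contains (R1). It contains (R2) by \eqref{flip} and the formula $\xi(a_i)=\ad(a_i)^{2n-1}(t_{ij}+t_{ik})$.

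We treat (R3), (R4), (R5) in this order. Modulo the preceding relations,
\begin{align*}
[a_j,[a_i,b_j]+t_{ij}]&\equiv[a_i+a_j,t_{ij}]\equiv0\ ,\\
[a_j,b_1+b_2+b_3]&\equiv0\ ,\\
[a_j,[b_i,b_j]]&\equiv[b_i+b_j,t_{ij}]\equiv0\ .
\end{align*}
So in each case $o(r)$ commutes with $a_j$. For (R3) and (R5) it lies in $\kk_j$, and hence vanishes. For (R4) it commutes with $a_3$, so it vanishes in $\tg/\kk_1$. It also commutes with $a_1$, so it is zero.
\end{proof}

\begin{lem}\label{lemt4}
There is a morphism $\pi:\tg_4\to\tg$ with $\pi(T_{0i})=u_i$ and $\pi(T_{ij})=-t_{ij}$ for $i,j\geq1$. It satisfies $\pi(T_{0i}+T_{0j}+T_{ij})=(t-u)_k$.
\end{lem}

\begin{proof}
We have $u=a+c(\ad\,b)t$, where $c(x)=x^{-1}-(e^x-1)^{-1}$ satisfies $c(x)+c(-x)=1$. By \eqref{flip}, $u_1+u_2+u_3=t_{12}+t_{13}+t_{23}$. Equivalently,
$$V:=u_i+u_j-t_{ij}=(t-u)_k=-\frac{\ad(b_k)}{1-e^{-\ad(b_k)}}\,a_k\ .$$
By (R1), $t_{ij}$ commutes with $u_k$, with $V$ and with $t_{ik}+t_{jk}$. The only remaining relation is $[u_i,V]=0$.

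Let $S_i=e^{\ad(b_i)}$. Then $S_iu_i=u_i-t_{ij}-t_{ik}$ by \eqref{udef}. The last expression for $V$, together with $[b_i,a_k]=t_{ik}$ and \eqref{flip}, gives $S_iV=V-t_{ik}$. Hence
$$S_i[u_i,V]-[u_i,V]=[V-u_i+t_{ij},t_{ik}]=[u_j,t_{ik}]=0\ .$$
So $[u_i,V]\in\kk_i$ commutes with $b_i$. It has weight two, and therefore vanishes.
\end{proof}

\subsection{Proof of proposition \ref{proppentagon}}
Suppose that $\phi\equiv f\pmod{\dd^d}$, where $d=w$ or $w+1$. Write $f=\mu(\xi)$ with $\xi\in\uh$. By the strictness of $\iota$,
$$\xi(u)\equiv[u,\phi(u,t)]\pmod{\dd^d}\ .$$
The involution $(a,b)\mapsto(-a,-b)$ commutes with $\xi$, fixes $t$ and sends $u$ to $t-u$. So the same congruence holds with $t-u$ in place of $u$.

Put $\varphi(x,y)=\phi(x,-y)$, $\Pi=\Pi(\varphi)$, $U=u_1$ and $V=(t-u)_3$. By lemma \ref{lemextend}, we have modulo $\dd^d\tg$
$$\xi(U)\equiv[U,\varphi(U,-t_{12}-t_{13})]\ ,\qquad\xi(V)\equiv[V,\varphi(V,-t_{13}-t_{23})]\ .$$
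Applying $\xi$ to $[U,V]=0$ gives
$$\ad(U)\,\ad(V)\big(\varphi(U,-t_{12}-t_{13})-\varphi(V,-t_{13}-t_{23})\big)\in\dd^d\ .$$
The expression in parentheses is the image under $\pi$ of the first two terms of $\Pi$. Here we use that $T_{12}$ commutes with $T_{01}+T_{02}$ and $T_{13}+T_{23}$, and that $\varphi$ has no linear term. The third term of $\Pi$ commutes with $T_{01}$, and the fourth with $T_{01}+T_{02}+T_{12}$. Therefore
\begin{equation}\label{adad}
\ad(U)\,\ad(V)\,\pi(\Pi)\in\dd^d\ .
\end{equation}

Let $p_i$ be the endomorphism of $\tg_4$ which kills the $T_{ij}$, $j\neq i$, and fixes the other generators. Its kernel is the subalgebra generated by these $T_{ij}$. Substitution shows that
$$p_1\Pi=p_3\Pi=0\ ,\qquad p_0\Pi=\varphi(T_{12},T_{23})\ .$$
In particular $\pi(\Pi)\in\kk_1\cap\kk_3$. Suppose that its first non-zero component $Y$ has depth $<d$. Since $U\equiv a_1$ and $V\equiv-a_3$ modulo $\dd^1$, equation \eqref{adad} gives $[a_1,[a_3,Y]]=0$. As $Y\in\kk_1\cap\kk_3$ has weight $\geq2$, lemma \ref{lemfibre} gives first $[a_3,Y]=0$ and then $Y=0$, a contradiction. Thus $\pi(\Pi)\in\dd^d$.

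Write $\Pi=Q(T_{01},T_{12},T_{13})$ for a Lie polynomial $Q$ of degree $w$. If $Q\neq0$, let $Q_r$ be its part of lowest degree $r$ in the last two variables. Then
$$\pi(\Pi)\equiv Q_r(a_1,-t_{12},-t_{13})\pmod{\dd^{r+1}}\ .$$
The elements $a_1$, $t_{12}+t_{13}=[a_1,b_1]$ and $t_{13}$ satisfy no relation in $\kk_1$, because their leading words $a_1$, $b_1a_1$, $t_{13}$ begin with different letters. So the right-hand side is non-zero, and $r\geq d$.

If $d=w$, it follows that $Q$ does not involve $T_{01}$. Then $\Pi=p_0\Pi=\varphi(T_{12},T_{23})$, which is the pentagon equation. If $d=w+1$, then $Q=0$. So $\varphi(T_{12},T_{23})=0$, and $\varphi=0$ because $T_{12},T_{23}$ generate a free Lie algebra.\qed

\section{Proof of the presentation of $\Lo$}\label{sectfree}

The relations in theorem \ref{thmstructure} (2) hold because $\uh$ vanishes in weight zero; compare \cite[Corollary 10.17]{Anat}. The Lie algebra which they present is spanned by $\psi_{-1}$ and by the subalgebra, of positive weights, generated by the $\ad(\psi_{-1})^k\psi_{2n+1}$ with $k\leq2n$. By theorem \ref{thmpsi}, it remains to prove the following.

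\begin{prop}\label{propfree}
The derivations $K_{m,k}=\ad(\eps_0)^kK_m$, for $0\leq k\leq m$, freely generate a Lie subalgebra of $\der$.
\end{prop}

We use a variant of the Magnus cocycle in which $b$ is translated by a scalar $s$, and examine its growth in $e^s$.

\subsection{A cocycle}
Let $R=\Q((s))\langle\langle a,b\rangle\rangle$ and $\lambda=e^s$. Let $\nu:\U\to R$ be the substitution $(a,b)\mapsto(a,b+s)$. It fixes the Lie series of positive weight, and $\nu(g)=\lambda g$. For $\delta\in\der$, let $\bar\delta$ be the continuous $\Q((s))$-linear derivation of $R$ sending $a,b$ to $\nu(\delta a),\nu(\delta b)$. Then $\bar\delta\nu=\nu\delta$, and $\delta\mapsto\bar\delta$ preserves brackets.

Let $J\subset\U$ be the augmentation ideal. It is a free left $\U$-module on $a,b$, and also on $u,g-1$. Call a linear map $\nabla:J\to R$ \emph{semilinear} if $\nabla(xy)=\nu(x)\nabla(y)$ for $x\in\U$, $y\in J$. A semilinear map which kills $g-1$ and $t$ is zero. Indeed it kills $b$, and then it kills $a$, because $t=ab-ba$ and $b+s$ is invertible.

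Now let $\nabla$ be the semilinear map defined by
$$\nabla(g-1)=\lambda g\ ,\qquad\nabla(u)=u+(\lambda g-1)^{-1}u\ .$$
For $x\in\LL$ of positive weight, the identity $Sx+(Sx)(g-1)=gx$ gives
\begin{equation}\label{nablaS}
\nabla(Sx)=\lambda g\,(\nabla x-x)\ .
\end{equation}
In particular $\nabla(Su)=\nabla u$, so $\nabla t=0$. For $\delta\in\der$, the map $\nabla\delta-\bar\delta\nabla$ is semilinear and kills $t$. Evaluating it on $g-1$, we deduce that for all $x\in J$
$$\nabla(\delta x)=\bar\delta(\nabla x)+(\nabla x)\,j(\delta)\ ,\qquad\hbox{where }j(\delta)=\nabla X-\nu(X)\ ,\ X=g^{-1}\delta g\ .$$
Applying this formula twice yields
\begin{equation}\label{cocycle}
j([\delta,\delta'])=\bar\delta\,j(\delta')-\bar\delta'\,j(\delta)-[j(\delta),j(\delta')]\ .
\end{equation}

\subsection{Proof of proposition \ref{propfree}}
The element $\lambda$ is transcendental over $\Q(s)$. Let $R_n\subset R$ consist of the series whose coefficients lie in $\Q(s,\lambda)$ and have degree $\leq n$ as rational functions of $\lambda$. Then $R_nR_{n'}\subset R_{n+n'}$, and each $\bar\delta$ preserves $R_n$.

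We have $j(\eps_0)=0$. Expanding in powers of $g-1$ shows that $j(N)=(\lambda g-1)^{-1}u\in R_{-1}$. By \eqref{nablaS},
$$\nabla(St)=-\lambda gt\ ,\quad\nabla(S^{-1}t)=S^{-1}t\ ,\quad\nabla(S^{-2}t)=S^{-2}t+\lambda^{-1}g^{-1}S^{-1}t\ .$$
Hence $j(K)\equiv-\lambda gt\pmod{R_0}$. Since $N^m(gt)=gu^mt$, equation \eqref{cocycle} gives by induction
$$j(K_{m,k})\equiv-\lambda\,\ell_{m,k}\pmod{R_0}\ ,\qquad\ell_{m,k}=g\,p_{m,k}(u,b+s)\,t\ .$$
Here $p_{m,k}(u,b)=\eps_0^k(u^m)$ is $k!$ times the sum of all words with $m-k$ letters $u$ and $k$ letters $b$.

Suppose that a non-zero Lie polynomial $Q$ vanishes on the $K_{m,k}$, and let $Q_r$ be its part of highest degree $r$. By \eqref{cocycle} again,
$$0=j\big(Q(K_{m,k})\big)\equiv-\lambda^rQ_r(\ell_{m,k})\pmod{R_{r-1}}\ .$$
The coefficients of $Q_r(\ell_{m,k})$ are polynomials in $s$, so they vanish. Set $s=0$ and conjugate by $g$. Since $tg=[u,g]$, we find that $Q_r$ vanishes on the elements $p_{m,k}(u,b)\,[u,g]$.

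On the other hand, $u$, $b$ and $[u,g]$ generate a free associative algebra. To see this, encode $b^{k_0}u\,b^{k_1}\cdots u\,b^{k_n}$ by $z_0^{k_0}\cdots z_n^{k_n}$. A word in $u,b,[u,g]$ becomes a monomial times $\prod_{i\in I}(e^{z_i}-e^{z_{i-1}})$, where $I\subset\{1,\ldots,n\}$ records the positions of $[u,g]$. These functions are linearly independent, because the $e^{z_i}-e^{z_{i-1}}$ are algebraically independent over $\Q(z_0,\ldots,z_n)$.

The $p_{m,k}(u,b)$ are linearly independent, so the products $p_{m,k}(u,b)[u,g]$ also generate a free associative algebra. Hence $Q_r=0$, a contradiction.\qed

\end{document}
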